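\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\pbp}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\title{Long time existence of the Li--Yuan--Zhang flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E30; Secondary 32Q15, 32W20}

\begin{document}

\begin{abstract}
Li, Yuan and Zhang coupled the K\"ahler--Ricci flow with the heat flow of a closed $(1,1)$-form, so that the fixed points have constant scalar curvature. We prove that this flow exists as long as the class of the metric remains K\"ahler, which confirms their conjecture. In particular, the class-preserving flow exists for all time from any smooth initial data. The main step is a non-collapsing estimate which depends on the initial data only through the $L^\infty$ norms of two potentials. Together with an eigenvalue estimate, it also gives convergence in Einstein classes and near the canonical class.
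\end{abstract}

\maketitle

\section{Introduction}

In the 1980s, Calabi \cite{Ca} proposed to find constant scalar curvature K\"ahler (cscK) metrics by a parabolic flow, and Cao \cite{Cao} showed that the K\"ahler--Ricci flow produces K\"ahler--Einstein metrics when $c_1\le0$. The K\"ahler--Ricci flow cannot reach a cscK metric which is not Einstein. The Calabi flow can, but it has order four, and a finite time singularity on $\mathbb{CP}^{10}$ is constructed in the recent preprint \cite{OA}. The pseudo-Calabi flow \cite{CZ} has order two but is nonlocal; see \cite{CT,TZh} for recent work on it.

Li, Yuan and Zhang \cite{LYZ} introduced a flow which is both local and of order two. Let $M$ be a compact connected K\"ahler manifold of dimension $n$ and let $\la\in\mathbb R$. A K\"ahler form $\om$ and a closed real $(1,1)$-form $\al$ evolve by
\begin{equation}\label{flow}
\left\{\begin{aligned}
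\p_t\om&=-\Ric(\om)+\la\om+\al, &\qquad \om(0)&=\om_0,\\
\p_t\al&=\pbp\,\tr_\om\al, & \al(0)&=\al_0.
\end{aligned}\right.
\end{equation}
By the K\"ahler identities, the second equation is the heat equation of the $\bar\p$-Laplacian of $\om$. At a fixed point $\tr_\om\al$ is constant, and so $\om$ is cscK. In this paper, we determine the maximal existence time of \eqref{flow} and discuss its behavior as $t\to\infty$.

\subsection{The maximal existence time}

Along \eqref{flow} the class of $\al$ is constant, and the class of $\om$ is
\[
[\om](t)=e^{\la t}\Big([\om_0]+s(t)\big([\al_0]-2\pi c_1(M)\big)\Big),\qquad s(t)=\int_0^te^{-\la r}\,dr .
\]
When $\al_0=0$, the flow is the K\"ahler--Ricci flow, and Tian--Zhang \cite{TZ} proved that it exists until this class leaves the K\"ahler cone. The analogous characterization for \eqref{flow} was conjectured by Li, Yuan and Zhang; see Conjecture 3.5 in the recent survey \cite{LL}.

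As far as we know, the earlier extension results in arbitrary dimension are all conditional. In \cite{LYZ} the flow is continued as long as the curvature tensor is bounded, provided $\al_0\ge0$. Li--Yuan \cite{LY} improved this criterion by local curvature estimates. Fei--Guo--Phong \cite{FGP} multiplied the second equation by a parameter $\kappa>0$. For $\kappa\neq1$ they derived all higher estimates from $C^0$ bounds on $\om$ and $\al$, and they obtained convergence in some situations, including on Riemann surfaces. Our main result concerns the original flow, $\kappa=1$.

\begin{theo}\label{main}
For any $\la\in\mathbb R$, any K\"ahler form $\om_0$ and any smooth closed real $(1,1)$-form $\al_0$, the maximal existence time of the smooth solution of \eqref{flow} is
\[
T^*=\sup\{t>0\;|\;[\om](t)\text{ is a K\"ahler class}\}.
\]
\end{theo}

No sign is imposed on $\al_0$, and no curvature bound is assumed. The case relevant to cscK metrics is the one in which the class does not move, that is,
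\begin{equation}\label{norm}
2\pi c_1(M)=\la[\om_0]+[\al_0].
\end{equation}
For any given $\om_0$ and $\la$, this can be arranged by the choice of $\al_0$.

\begin{cor}\label{cor}
Under \eqref{norm}, the flow exists for all time, in every K\"ahler class and from all smooth initial data.
\end{cor}

\subsection{K\"ahler non-collapsing along the flow}

Theorem \ref{main} follows from an a priori estimate which prevents the K\"ahler form from degenerating pointwise. We state it here under \eqref{norm}. The general version is Proposition \ref{all}.

\begin{theo}\label{noncollapse}
Assume \eqref{norm}, and fix a K\"ahler form $\chi\in[\om_0]$ and a smooth form $\theta\in[\al_0]$. Suppose that
\[
\om_0=\chi+\pbp\vp_0,\qquad \al_0=\theta+\pbp f_0,\qquad \osc\vp_0+\osc f_0\le\La.
\]
Then for any $T>0$ there is a constant $C=C(\La,T,\la,\chi,\theta)$ such that
\[
C^{-1}t\,\chi\le\om(t)\le e^{C/t}\chi,\qquad t\in(0,T].
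\]
For $0<\tau\le t\le T$, the $C^k$ norms of $\om(t)$ and $\al(t)$ are bounded in terms of $k$, $\tau$ and the same data.
\end{theo}

The starting point is the decomposition method of Li--Zheng \cite{LZ}. They write the scalar curvature equation as a Monge--Amp\`ere equation coupled with its linearization. The source of the linear equation is the trace of a fixed form with respect to the unknown metric, and they remove it by adding to the unknown a large positive or negative multiple of the K\"ahler potential. The Chern--Lu inequality then gives the second order estimate, provided the Ricci curvature is bounded below. Chen--Cheng \cite{CC} later removed this hypothesis. They first bound the Laplacian of the potential in every $L^p$, and then run a Moser iteration on the sum of this Laplacian and $e^{F/2}|\nabla F|^2$, where $F$ is the log volume ratio. A version of their argument based on the Chern--Lu inequality appears in Fong--Liu \cite{FL}.

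Write $\om=\chi+\pbp\vp$ and $\al=\theta+\pbp f$. The decomposition bounds $\vp$ and $f$ along \eqref{flow}. It does not bound $F$, since the heat equation for $F$ has the source $\Delta f$. This blocks the integral estimates, which use a bound on $F$ from the outset. Our main observation is that the decomposition can be used a second time, at the level of derivatives. For $A$ large, set
\[
h=f+A\vp,\qquad\beta=\theta+A\chi .
\]
Then the function
\begin{equation}\label{keyq}
e^{-h/2}\big(|\p h|^2_\om+4\tr_\om\beta\big)
\end{equation}
satisfies a pointwise differential inequality in which the terms of leading order have a good sign. The weight $e^{-h/2}$ is the one of Chen--Cheng. The gain comes from putting the same weight on both summands, with a coefficient in a specific range, and from the symmetry of the difference of two K\"ahler connections. The maximum principle then bounds \eqref{keyq} and $F$ at the same time, and no Sobolev inequality is needed.

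\subsection{Convergence}

By Theorem \ref{noncollapse}, uniform bounds for all time follow from bounds on the oscillations of $\vp$ and $f$. We obtain these in two situations. The first has no restriction on the size of the initial data.

\begin{theo}\label{einstein}
Assume \eqref{norm} with $[\al_0]=0$. If $\la>0$, assume also that $M$ admits a K\"ahler--Einstein metric and has no nonzero holomorphic vector fields. Then $\om(t)$ converges to the K\"ahler--Einstein metric in $[\om_0]$ and $\al(t)$ converges to $0$, exponentially fast in $C^\infty$.
\end{theo}

In the second, the limit is in general not Einstein.

\begin{theo}\label{near}
Suppose that $\Ric(\om_{KE})=-\om_{KE}$ and $\la=-1$. For any $\La>0$ there is $\epsilon>0$ with the following property. Let $\theta$ be an $\om_{KE}$-harmonic real $(1,1)$-form with $|\theta|_{\om_{KE}}\le\epsilon$, and let
\[
\om_0=\om_{KE}+\theta+\pbp\vp_0,\qquad\al_0=\theta+\pbp f_0,\qquad\osc\vp_0+\osc f_0\le\La .
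\]
Then $\om(t)$ converges exponentially fast in $C^\infty$ to a cscK metric.
\end{theo}

As in \cite{LZ}, the exponential rate comes from combining compactness with a lower bound for a first eigenvalue. We do not prove convergence in an arbitrary cscK class. Remark \ref{unstable} indicates that such a result would need a restriction on $\la$.

\subsection{The organization}

In Section 2, we reduce the flow to a system for two potentials. In Section 3, we establish the a priori estimates and prove Theorems \ref{main} and \ref{noncollapse}. In Section 4, we prove an exponential decay estimate and use it to show Theorems \ref{einstein} and \ref{near}.

\section{The flow on the level of potentials}

We write $\om=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and
\[
\Delta u=g^{i\bar j}u_{i\bar j},\qquad\Box=\p_t-\Delta,\qquad\langle\p u,\p w\rangle=g^{i\bar j}u_iw_{\bar j}.
\]
Norms, traces and covariant derivatives refer to $\om(t)$. For a volume form $\Omega$ we put $\Ric(\Omega)=-\pbp\log\Omega$. We write $u_\pm=\max(\pm u,0)$.

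\begin{defi}
A \emph{reference system} on $[0,T]$ consists of a smooth family of K\"ahler forms $\chi=\chi_t$, $t\in[0,T]$, a smooth closed real $(1,1)$-form $\theta$ and a smooth positive volume form $\Omega$, such that
\[
\p_t\chi=\la\chi+\theta-\Ric(\Omega).
\]
\end{defi}

For every $T<T^*$ there is a reference system with $\chi_0=\om_0$ and $\theta=\al_0$. Indeed, choose $\xi\in[\al_0]-2\pi c_1(M)$ with $\om_0+s(T)\xi>0$. Then take $\chi_t=e^{\la t}(\om_0+s(t)\xi)$, and take $\Omega$ with $\Ric(\Omega)=\al_0-\xi$. Under \eqref{norm}, any fixed K\"ahler form $\chi\in[\om_0]$ and any $\theta\in[\al_0]$ belong to a reference system, with $\Ric(\Omega)=\la\chi+\theta$.

Fix a reference system, and suppose that $\om_0=\chi_0+\pbp\vp_0$ and $\al_0=\theta+\pbp f_0$. Then \eqref{flow} is equivalent to
\begin{equation}\label{pot}
\left\{\begin{aligned}
\p_t\vp&=\log\frac{\om^n}{\Omega}+\la\vp+f, &\qquad\om&=\chi+\pbp\vp,\\
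\p_tf&=\tr_\om\al, &\al&=\theta+\pbp f,
\end{aligned}\right.
\end{equation}
with initial values $\vp_0$, $f_0$. One direction follows by applying $\pbp$. For the other, define $f$ and $\vp$ by solving the two equations on the left as ordinary differential equations. Then $\al=\theta+\pbp f$, and $\om-\chi-\pbp\vp$ solves $\p_t(\cdot)=\la(\cdot)$ with zero initial value.

The principal part of the linearization of \eqref{pot} is triangular, with diagonal entries $\Box$. The system is therefore parabolic in the sense of Petrovskii, and it has a unique smooth solution for a short time (cf. \cite{LYZ,FGP}).

Set $v=\p_t\vp$. From \eqref{pot} we have
\begin{align}
\Box\vp&=v-n+\tr_\om\chi,\qquad\qquad\Box f=\tr_\om\theta,\label{boxphi}\\
\Box v&=\la v+\tr_\om\al+\tr_\om\p_t\chi .\label{boxv}
\end{align}

\section{A non-collapsing theorem}

In this section $(\vp,f)$ is a smooth solution of \eqref{pot} on $[0,T']$, where $T'\le T$ and
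\[
\|\vp_0\|_{L^\infty}+\|f_0\|_{L^\infty}\le\La .
\]
The positive constants $C$ and $c$ depend only on $M$, $\La$, $\la$, $T$, a positive lower bound for $\chi$, and bounds for the derivatives of $\chi$, $\theta$ and $\log\Omega$. They do not depend on $T'$.

\subsection{Zero order estimate}

\begin{lem}\label{zero}
We have $|\vp|+|f|\le C$.
\end{lem}

\begin{proof}
Let $m(t)=\sup_M|\vp|+\sup_M|f|$ and $F=\log(\om^n/\chi^n)$. Choose $B\ge1$ with $\pm\theta\le(B-1)\chi$. Since $\tr_\om\chi\ge ne^{-F/n}$, we have $\tr_\om\chi+BF\ge-C$. Hence by \eqref{boxphi},
\begin{equation}\label{decomp}
\Box(B\vp\pm f)\ge\tr_\om\chi+Bv-Bn\ge-C(1+m).
\end{equation}
The minimum principle gives
\[
|f|\le B\vp+C+C\int_0^tm(r)\,dr .
\]
At a spatial maximum of $\vp$ we have $F\le0$, and so $\p_t\vp\le C(1+m)$. Thus $\vp\le C+C\int_0^tm$. Together these inequalities give $m(t)\le C+C\int_0^tm$, and the lemma follows from Gronwall's inequality.
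\end{proof}

\subsection{A differential inequality}

The bisectional curvature of $\theta+A\chi$ is $O(A^{-1})$ as $A\to\infty$. We can therefore fix $A\ge1$ such that, for all $t\in[0,T]$, the form $\beta=\theta+A\chi$ satisfies $\beta\ge\chi$ and
\begin{equation}\label{bisec}
R^\beta(X,\bar X,Y,\bar Y)\le\tfrac14|X|^2_\beta|Y|^2_\beta .
\end{equation}
Put
\[
h=f+A\vp,\qquad x=|\p h|^2,\qquad b=\tr_\om\beta,\qquad W=x+4b .
\]
Then $\al+A\om=\beta+\pbp h$. By \eqref{flow} and \eqref{boxphi},
\begin{align}
\p_tg_{i\bar j}&=-R_{i\bar j}+h_{i\bar j}+\beta_{i\bar j}+(\la-A)g_{i\bar j},\label{gdot}\\
\Box h&=b+A(v-n).\label{boxh}
\end{align}

At a given point, choose a frame in which $g_{i\bar j}=\delta_{ij}$ and $\beta_{i\bar j}=\beta_i\delta_{ij}$. Let $\Gamma^p_{ij}$ be the Christoffel symbols of $\om$ minus those of $\beta$. This is a tensor, and it is symmetric in $i,j$ because both metrics are K\"ahler. Set
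\[
G=\sum_{p,i,j}\beta_p|\Gamma^p_{ij}|^2,\qquad y=\sum_p\beta_p|h_p|^2\le bx,
\]
and
\[
D_0=\sum_{i,j}\big|h_{ij}-\tfrac12h_ih_j\big|^2+\sum_{i,j}\big|h_{i\bar j}+2\beta_{i\bar j}\big|^2+G+bW .
\]

\begin{lem}\label{sym}
We have $|\p b|^2\le bG$ and $|\langle\p b,\p h\rangle|^2\le\frac12(bx+y)\,G$.
\end{lem}

\begin{proof}
Since $\nabla_i\beta_{j\bar k}=-\Gamma^p_{ij}\beta_{p\bar k}$, we have $b_i=-\sum_j\beta_j\Gamma^j_{ij}$. The first inequality follows from the Cauchy--Schwarz inequality. By the symmetry of $\Gamma$,
\[
\langle\p b,\p h\rangle=-\sum_{p,i,j}\beta_p\Gamma^p_{ij}\cdot\tfrac12\big(\delta_{pj}h_{\bar i}+\delta_{pi}h_{\bar j}\big).
\]
Moreover
\[
\sum_{p,i,j}\beta_p\cdot\tfrac14\big|\delta_{pj}h_{\bar i}+\delta_{pi}h_{\bar j}\big|^2=\tfrac12(bx+y).
\]
A second use of the Cauchy--Schwarz inequality gives the second inequality.
\end{proof}

The next lemma is the main computation of the paper.

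\begin{lem}\label{key}
The function $P=e^{-h/2}W$ satisfies
\begin{align}
e^{h/2}\,\Box P&\le-\tfrac1{10}D_0+2A|\p v|\sqrt x-\tfrac A2\,vW+CW,\label{boxP}\\
e^{h/2}\,|\p P|&\le10\sqrt{WD_0}.\label{dP}
\end{align}
\end{lem}

\begin{proof}
Repeated indices are summed, and so are the indices inside a squared modulus. The Bochner formula, \eqref{gdot} and \eqref{boxh} give
\begin{equation}\label{e1}
\Box x=-|h_{ij}|^2-|h_{i\bar j}|^2-h_{i\bar j}h_jh_{\bar i}-y+(A-\la)x+2\re\langle\p b+A\p v,\p h\rangle .
\end{equation}
The Chern--Lu formula \cite{Lu} reads
\[
\Delta b=G+R_{i\bar j}\beta_{j\bar i}-R^\beta_{i\bar ik\bar k}.
\]
By \eqref{bisec}, \eqref{gdot} and $|\tr_\om\p_t\beta|\le Cb$, it follows that
\begin{equation}\label{e2}
\Box b\le-G-h_{i\bar j}\beta_{j\bar i}-|\beta_{i\bar j}|^2+\tfrac14b^2+Cb .
\end{equation}
The product rule gives
\begin{equation}\label{e3}
e^{h/2}\,\Box P=\Box x+4\Box b-\big(\tfrac12\Box h+\tfrac14x\big)W+\re\langle\p W,\p h\rangle .
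\end{equation}
Here $x_i=h_{ij}h_{\bar j}+h_{i\bar j}h_j$, so that
\begin{align*}
\re\langle\p W,\p h\rangle&=\re(h_{ij}h_{\bar i}h_{\bar j})+h_{i\bar j}h_jh_{\bar i}+4\re\langle\p b,\p h\rangle,\\
\big(\tfrac12\Box h+\tfrac14x\big)W&=\tfrac14x^2+\tfrac32bx+2b^2+\tfrac A2(v-n)W .
\end{align*}

We substitute these identities, \eqref{e1} and \eqref{e2} into \eqref{e3}. The two terms $h_{i\bar j}h_jh_{\bar i}$ cancel. The other terms with second derivatives of $h$ form two squares:
\begin{align*}
-|h_{ij}|^2+\re(h_{ij}h_{\bar i}h_{\bar j})-\tfrac14x^2&=-\big|h_{ij}-\tfrac12h_ih_j\big|^2,\\
-|h_{i\bar j}|^2-4h_{i\bar j}\beta_{j\bar i}-4|\beta_{i\bar j}|^2&=-\big|h_{i\bar j}+2\beta_{i\bar j}\big|^2 .
\end{align*}
Thus
\begin{align*}
e^{h/2}\,\Box P\le{}&-\big|h_{ij}-\tfrac12h_ih_j\big|^2-\big|h_{i\bar j}+2\beta_{i\bar j}\big|^2-b^2\\
&-4G+6\re\langle\p b,\p h\rangle-y-\tfrac32bx\\
&+2A|\p v|\sqrt x-\tfrac A2vW+CW .
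\end{align*}
By Lemma \ref{sym},
\[
6\re\langle\p b,\p h\rangle\le\tfrac{15}4G+\tfrac65(bx+y).
\]
Since $y\le bx$, the second line is therefore at most
\[
-\tfrac14G+\tfrac15y-\tfrac3{10}bx\le-\tfrac14G-\tfrac1{10}bx .
\]
As $b^2+\frac1{10}bx\ge\frac1{10}bW$, this proves \eqref{boxP}.

For \eqref{dP}, we write
\[
e^{h/2}P_i=\big(h_{ij}-\tfrac12h_ih_j\big)h_{\bar j}+\big(h_{i\bar j}+2\beta_{i\bar j}\big)h_j-2\beta_{i\bar j}h_j+4b_i-2bh_i .
\]
Each of $\sqrt{xD_0}$, $b\sqrt x$ and $|\p b|$ is at most $\sqrt{WD_0}$, and \eqref{dP} follows.
\end{proof}

The quantity $D_0$ does not control $x^2$. We gain this term by making the weight slightly more convex. By Lemma \ref{zero} there is $L\ge1$, with $L\le C$, such that $|h|\le L$. Set
\[
\sigma=10^{-4}L^{-2},\qquad Q=e^{\sigma h^2}P,\qquad D=D_0+xW .
\]
Then $cW\le Q\le CW$ and $D\ge(x+b)W\ge\frac14W^2$.

\begin{lem}\label{Q}
The following inequalities hold:
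\begin{gather}
v_-\le C+n\log(1+b),\label{vlow}\\
Q\le C\sqrt D,\qquad|\p Q|\sqrt Q\le CD,\qquad\Box v\le\la v+C\sqrt D+C,\label{aux}\\
\Box Q\le-cD+C|\p v|\sqrt Q+C.\label{boxQ}
\end{gather}
\end{lem}

\begin{proof}
The arithmetic--geometric mean inequality gives $\om^n\ge(n/b)^n\beta^n$. With \eqref{pot} and Lemma \ref{zero}, this proves \eqref{vlow}.

The first inequality in \eqref{aux} was noted above. By \eqref{dP},
\[
|\p Q|\le C\big(\sqrt{WD_0}+W\sqrt x\big)\le C\sqrt{QD},
\]
which gives the second. The third follows from \eqref{boxv}, because
\[
\al=(\pbp h+2\beta)-\beta-A\om\qquad\text{and}\qquad|\tr_\om\p_t\chi|\le Cb .
\]

Finally, the product rule and \eqref{dP} give
\[
e^{h/2-\sigma h^2}\,\Box Q\le e^{h/2}\,\Box P+2\sigma hW\,\Box h-2\sigma xW+40\sigma L\sqrt{xWD_0}.
\]
The last term is at most $\sigma xW+400\sigma L^2D_0$. Also $2\sigma hWb\le2\sigma LD_0$, and $402\sigma L^2\le\frac1{20}$. Hence by \eqref{boxh} and \eqref{boxP},
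\[
e^{h/2-\sigma h^2}\,\Box Q\le-\tfrac1{20}D_0-\sigma xW+2A|\p v|\sqrt x-A\big(\tfrac12-2\sigma h\big)vW+CW .
\]
Since $0\le\frac12-2\sigma h\le1$, the last two terms are at most $(Av_-+C)W$. By \eqref{vlow}, this is bounded by $CW(1+\log(1+W))$. It is therefore absorbed, up to a constant, by a small multiple of $D\ge\frac14W^2$. This proves \eqref{boxQ}.
\end{proof}

\subsection{Second order estimate}

Inequality \eqref{boxQ} contains $\p v$, and the inequality for $v$ contains $\sqrt D$. We do not estimate $\p v$ separately. Instead we apply the maximum principle to a sum of $v$ and $Q$, at whose critical points $\p v$ is determined by the other terms. The time weight is the one used for the K\"ahler--Ricci flow in \cite{TZ}.

\begin{prop}\label{second}
For $t\in(0,T']$ we have $v+Q\le C/t$ and
\[
C^{-1}t\,\chi\le\om\le e^{C/t}\chi .
\]
\end{prop}

\begin{proof}
Choose $K\le C$ such that $K-\vp\ge2+|\la|T$. For a constant $\delta\in(0,1)$ to be fixed, consider
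\[
H=t(v+\delta Q)+\tfrac12(K-\vp)^2 .
\]
At $t=0$ we have $H\le C$. Suppose that the maximum of $H$ on $M\times[0,T']$ is attained at a point with $t>0$. We compute at this point.

By \eqref{boxphi},
\[
\Box\tfrac12(K-\vp)^2\le-(K-\vp)v-|\p\vp|^2+C .
\]
Together with Lemma \ref{Q}, this gives
\begin{align*}
0\le\Box H\le{}&\big(1+\la t-(K-\vp)\big)v+\delta Q-|\p\vp|^2+C\\
&+t\big(C\sqrt D-c\delta D+C\delta|\p v|\sqrt Q\big),
\end{align*}
with constants independent of $\delta$. The coefficient of $v$ lies in $[-C,-1]$. By \eqref{vlow}, the first term is therefore at most $-v_++CQ+C$.

Since $\p H=0$, we have $t\,\p v=-t\delta\,\p Q+(K-\vp)\p\vp$. Hence by \eqref{aux},
\[
Ct\delta|\p v|\sqrt Q\le C_1t\delta^2D+|\p\vp|^2+CQ .
\]
We now fix $\delta$ with $C_1\delta\le c/4$, and let the constants depend on it. Using $C\sqrt D\le\frac14c\delta D+C$, we obtain
\[
v_++\tfrac12c\delta\,tD\le CQ+C .
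\]
Multiplying by $t$ and using $Q^2\le CD$ gives
\[
tv_++c(tQ)^2\le C\,tQ+C .
\]
Thus $tQ\le C$ and $tv_+\le C$ at the maximum point. It follows that $H\le C$ everywhere, and so $v+\delta Q\le C/t$.

By \eqref{vlow}, $v\ge-\frac\delta2Q-C$. Therefore $Q\le C/t$ and $v\le C/t$. The first bound gives $\tr_\om\chi\le b\le C/t$, which is the lower bound for $\om$. The second gives $\om^n\le e^{C/t}\chi^n$, and the upper bound for $\om$ follows from these two.
\end{proof}

\subsection{Higher order estimates}

We use the following parabolic Evans--Krylov estimate (Chu \cite{Chu}; see also \cite{TWWY}). Let $w$ be a smooth solution of
\[
\p_tw=\log\det(w_{i\bar j})+\psi
\]
on a parabolic cylinder in $\mathbb C^n\times\mathbb R$. Suppose that $|w|\le N$, that $N^{-1}I\le(w_{i\bar j})\le NI$, and that $\|\psi\|_{C^{\gamma,\gamma/2}}\le N$. Then for some $\gamma'\in(0,\gamma]$, the $C^{2+\gamma',1+\gamma'/2}$ norm of $w$ on a smaller cylinder with the same top is bounded in terms of $n$, $N$, $\gamma$ and the two cylinders.

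\begin{prop}\label{all}
For any $k\ge0$ and $\tau>0$, the $C^k$ norms of $\vp$ and $f$ on $M\times[\tau,T']$ are bounded by a constant depending only on $k$, $\tau$ and the data listed at the beginning of this section.
\end{prop}

\begin{proof}
For $t\ge\tau/2$, Proposition \ref{second} and \eqref{vlow} show that $\om$ is uniformly equivalent to $\chi$ and that $|v|$ is bounded. Hence $\vp$ is Lipschitz in time and space. The equation $\Box f=\tr_\om\theta$ is uniformly parabolic with bounded right hand side. By Krylov--Safonov \cite{KS}, $f$ is bounded in $C^{\gamma,\gamma/2}$ for some $\gamma>0$, after slightly shrinking the time interval from the left.

In a coordinate ball, add to $\vp$ a smooth local potential of $\chi$. The sum satisfies the hypotheses of the estimate above. Thus $g_{i\bar j}$ is bounded in $C^{\gamma',\gamma'/2}$.

Suppose that $g_{i\bar j}$ is bounded in the parabolic H\"older space of order $l+\gamma'$. The Schauder estimates for $\Box f=\tr_\om\theta$ bound $f$ to order $l+2+\gamma'$. Each first spatial derivative of $\vp$ solves a linear equation with principal part $\Box$, whose right hand side is then bounded to order $l+\gamma'$. So $g_{i\bar j}$ is bounded to order $l+1+\gamma'$. The proposition follows by induction.
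\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{noncollapse}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be the maximal existence time. Clearly $T\le T^*$. Suppose that $T<T^*$, and choose a reference system on $[0,T]$ with $\chi_0=\om_0$ and $\theta=\al_0$. Take $\vp_0=f_0=0$. The estimates of Propositions \ref{second} and \ref{all} hold for every $T'<T$, with constants independent of $T'$. Hence $\om(t)$ and $\al(t)$ converge smoothly as $t\to T$, and the limit of $\om(t)$ is a K\"ahler form. Short time existence extends the solution beyond $T$, which is a contradiction.
\end{proof}

Under \eqref{norm} we have $[\om](t)=[\om_0]$, so Corollary \ref{cor} follows.

\begin{proof}[Proof of Theorem \ref{noncollapse}]
Subtract constants from $\vp_0$ and $f_0$ so that the sum of their $L^\infty$ norms is at most $\La$. Then apply Propositions \ref{second} and \ref{all} to the time independent reference system determined by $\chi$ and $\theta$.
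\end{proof}

\begin{rem}
Lemma \ref{key} uses that the same operator $\Box$ governs both $h$ and $b$. It does not apply to the flows of \cite{FGP} with $\kappa\ne1$.
\end{rem}

\section{The first eigenvalue and convergence}

In this section we assume \eqref{norm}, and $\chi$ is independent of time. We say that a solution is \emph{uniformly smooth} if, for $t\ge1$, the metrics $\om(t)$ are uniformly equivalent to $\chi$ and all $C^k$ norms of $\om(t)$ and $\al(t)$ are bounded. By Theorem \ref{noncollapse}, applied from every starting time, this holds whenever $\osc\vp+\osc f$ is bounded.

We also use a standard consequence of the parabolic Harnack inequality \cite{KS}. If $\om$ is uniformly equivalent to $\chi$ on $[t,t+1]$, then every smooth function $u$ satisfies
\begin{equation}\label{harnack}
\osc u(t+1)\le(1-c)\osc u(t)+2\sup_{M\times[t,t+1]}|\Box u|,
\end{equation}
where $c>0$ depends only on $\chi$ and the equivalence constant.

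\subsection{Exponential decay}

Let $\mu_1(t)$ be the first positive eigenvalue of $-\Delta$ at time $t$.

\begin{lem}\label{decay}
For any $\nu>\la_+$ there is $\epsilon_0=\epsilon_0(n,\la,\nu)>0$ with the following property. Suppose that a uniformly smooth solution satisfies
\[
\mu_1(t)\ge\nu,\qquad|\al|+|\p_t\om|\le\epsilon_0
\]
for all large $t$. Then it converges exponentially fast in $C^\infty$ to a fixed point of \eqref{flow}.
\end{lem}

\begin{proof}
All integrals are taken with respect to $\om^n$. The average of $\tr_\om\al$ is a cohomological constant. Let $u$ be $\tr_\om\al$ minus this constant. Then $\p_t\om=\pbp v$, $\p_t\al=\pbp u$ and $|u|\le C\epsilon_0$. Moreover
\[
\Box u=-\langle\p_t\om,\al\rangle,\qquad\Box v=\la v+u+\text{const},\qquad\p_t\om^n=\Delta v\,\om^n .
\]
Integration by parts gives $\int|\p_t\om|^2=\int(\Delta v)^2$, and the eigenvalue bound gives $\int(\Delta v)^2\ge\nu\int|\p v|^2$. Put $a=1-\la_+/\nu\in(0,1]$. With $C=C(n,\la,\nu)$, we have
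\begin{align*}
\frac d{dt}\int u^2&\le-2\nu\int u^2+C\epsilon_0\int\big(u^2+(\Delta v)^2\big),\\
\frac d{dt}\int|\p v|^2&\le-2\int\Delta v\,(\Delta v+\la v+u)+C\epsilon_0\int|\p v|^2\\
&\le-a\int(\Delta v)^2+a^{-1}\int u^2+C\epsilon_0\int(\Delta v)^2 .
\end{align*}
Let $Z=\int|\p v|^2+(a\nu)^{-1}\int u^2$. For $\epsilon_0$ small,
\[
\frac{dZ}{dt}\le-\frac a2\int(\Delta v)^2-\frac1{2a}\int u^2\le-\frac{a\nu}2Z .
\]
By interpolation with the uniform higher order bounds, $\p_t\om$ and $\p_t\al$ decay exponentially in every $C^k$. The lemma follows by integrating in time.
\end{proof}

\subsection{Proof of Theorem \ref{einstein}}

\begin{proof}[Proof of Theorem \ref{einstein}]
After a parabolic rescaling, $\la\in\{-1,0,1\}$. Let $\chi$ be the K\"ahler--Einstein metric in $[\om_0]$. It exists by \cite{Au,Yau} or by hypothesis, and it is unique (see \cite{BM} for $\la=1$). Take $\theta=0$ and $\Omega=\chi^n$. Then $\Box f=0$, so $f$ is uniformly bounded.

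In this proof we normalize $\vp$ by $\int_M\vp\,\chi^n=0$, so that $0\le\sup_M\vp\le C$. Put $V=\int_M\chi^n$, $F=\log(\om^n/\chi^n)$ and $v=F+\la\vp+f$. By Jensen's inequality,
\begin{equation}\label{phidot}
\p_t\vp=v-\frac1V\int_Mv\,\chi^n\ge v-C .
\end{equation}

\emph{Step 1: the energy bound.} Let $\mathcal M$ be the $K$-energy. The scalar curvature equals $n\la-\Delta(v-f)$. Therefore
\begin{equation}\label{mono}
\frac d{dt}\Big(\mathcal M(\vp)+\frac1V\int_Mf\,\om^n\Big)=-\frac1V\int_M|\p v|^2\,\om^n
\end{equation}
(compare the energy functionals in \cite{FGP}). Hence $\mathcal M$ is bounded above along the flow.

Under our hypotheses, $\mathcal M$ is bounded below and proper with respect to Aubin's functional $I(\vp)=\frac1V\int_M\vp(\chi^n-\om^n)$. For $\la=1$ this is Tian's theorem \cite{Ti}. For $\la\le0$ it holds because $\mathcal M$ dominates the entropy, which is at least $cI-C$ (cf. \cite[Section 2.1]{LZ}). So $I(\vp)\le C$. The uniform Skoda inequality on sets of bounded energy \cite{Ze,BBEGZ} then gives
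\begin{equation}\label{skoda}
\int_Me^{-3\vp}\chi^n\le C .
\end{equation}

\emph{Step 2: the oscillation bound.} Let $w=F+2f-\vp$ and $U=e^{F+w}$, so that $U\chi^n=e^w\om^n$. Since $\p_tF=\Delta v$ and $\p_tf=\Delta f$,
\[
\p_t\log U=2\Delta w+2(1+\la)\Delta\vp-\p_t\vp\le2\Delta w+C_2-(F+\la\vp).
\]
Here we used $\Delta\vp\le n$ and \eqref{phidot}. Note that $\int_Me^w\Delta w\,\om^n\le0$. With $r=F+\la\vp$ we have
\[
(C_2+1-r)\,U=(C_2+1-r)\,e^{2r}\,e^{2f-(1+2\la)\vp}\le Ce^{-3\vp}.
\]
By \eqref{skoda}, it follows that
\[
\frac d{dt}\int_MU\chi^n\le-\int_MU\chi^n+C .
\]
Since $U\ge ce^{2F}$, the density $e^F$ is uniformly bounded in $L^2(\chi^n)$. Ko{\l}odziej's estimate \cite{Ko} gives $\osc\vp\le C$. Thus the solution is uniformly smooth.

\emph{Step 3: convergence.} By \eqref{harnack}, $\osc f\to0$, so $\al\to0$ in $C^\infty$. By \eqref{mono}, the function $\int_M|\p v|^2\om^n$ is integrable in time. Its derivative is bounded, so it tends to zero, and $\p_t\om\to0$ in $C^\infty$. Every subsequential limit of $\om(t)$ is therefore K\"ahler--Einstein, and $\om(t)\to\chi$ by uniqueness.

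The first eigenvalue of $\chi$ is larger than $\la_+$. For $\la=1$ this is Matsushima's theorem \cite{Ma}, since there are no nonzero holomorphic vector fields. Lemma \ref{decay} now gives the exponential rate.
\end{proof}

\subsection{Proof of Theorem \ref{near}}

\begin{proof}[Proof of Theorem \ref{near}]
We may assume that $\La\ge1$ and $\epsilon\le\frac12$. Take $\chi=\om_{KE}+\theta$ and $\Omega=\om_{KE}^n$. Since harmonic forms make up a finite dimensional space, the constants of Section 3 are uniform in $\theta$. Below, $C$ and $c$ depend only on $\La$ and $\om_{KE}$.

Let $X(t)=\osc\vp$ and $Y(t)=\osc f$. Evaluating \eqref{pot} at the extrema of $\vp$ shows that, in the sense of upper Dini derivatives,
\begin{equation}\label{X}
X'\le-X+Y+C\epsilon .
\end{equation}

Suppose that at a time $t_0$ we have
\begin{equation}\label{ind}
X(t_0)\le\La+1,\qquad Y(t_0)\le\La .
\end{equation}
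Restart \eqref{pot} at $t_0$, after subtracting constants from both potentials. By Lemma \ref{zero}, $|\vp|+|f|\le C$ on $[t_0,t_0+2]$. Since $\pm\theta\le2\epsilon\chi$, the computation \eqref{decomp} gives
\[
\Box(4\epsilon\vp\pm f)\ge2\epsilon\,(\tr_\om\chi+2v-2n)\ge-C\epsilon .
\]
Hence $Y\le Y(t_0)+C\epsilon$ on $[t_0,t_0+2]$. On $[t_0+1,t_0+2]$, Proposition \ref{second} shows that $\om$ is uniformly equivalent to $\chi$, so $|\Box f|\le C\epsilon$. By \eqref{harnack},
\begin{equation}\label{Y}
Y(t_0+2)\le(1-c)Y(t_0)+C\epsilon .
\end{equation}
If $C\epsilon\le\min(c,\frac12)$, then \eqref{X} and \eqref{Y} show that \eqref{ind} holds at $t_0+2$.

By induction, \eqref{ind} holds at all even integers. So the solution is uniformly smooth, with bounds independent of $\epsilon$. In particular $\mu_1(t)\ge\nu>0$ for $t\ge1$, where $\nu$ is independent of $\epsilon$. From \eqref{X} and \eqref{Y} we also get
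\[
\limsup_{t\to\infty}(X+Y)\le C\epsilon .
\]
By interpolation, for large $t$ both potentials are within $C\sqrt\epsilon$ of constants in $C^4$. Thus $\om$ is within $C\sqrt\epsilon$ of $\om_{KE}$ in $C^2$, and $|\al|+|\p_t\om|\le C\sqrt\epsilon$. For $\epsilon$ small, Lemma \ref{decay} applies. The limit is a fixed point of \eqref{flow}, and so it is cscK.
\end{proof}

\begin{rem}\label{unstable}
On a flat torus, the pair $(\om,-\la\om)$ is a fixed point for every $\la$. On an eigenspace of $-\Delta$ with eigenvalue $\mu>0$, the linearization of \eqref{pot} at this point has characteristic equation
\[
z^2+(2\mu-\la)z+\mu^2=0 .
\]
Its roots have positive real part when $\la>2\mu$. So a cscK metric can be linearly unstable for large $\la$, although the flow exists for all time by Corollary \ref{cor}.
\end{rem}

\end{document}
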